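\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\detp}{{\det}_+}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Aleksandrov's determinant estimate and the sharp ABP exponent for integro-differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Aleksandrov--Bakelman--Pucci maximum principles for nonlocal operators with kernels $\Tr(A(x)N(dy))$, where $A$ is an $m\times m$ coefficient matrix and $N$ is an arbitrary matrix-valued L\'evy measure on $\R^n$ of order at least $\sigma$. The estimate holds with the $L^p$ norm of the inhomogeneous term whenever $p\geq m$ and $p>n/\sigma$, for every ellipticity ratio, and this range is optimal. Under a lower bound on $N$, it holds without uniform ellipticity and with Aleksandrov's weight $(\det A)^{-1/m}$. The proofs rest on a Monge--Amp\`ere mass inequality for nonlocal Hessians, which is obtained by counting meromorphic functions on a complex torus.
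\end{abstract}

\section{Introduction}

We consider nonlocal equations whose kernel depends on the point $x$ through an $m\times m$ matrix. Fix integers $n,m\geq1$ and a measure on $\R^n\setminus\{0\}$ with values in the symmetric $m\times m$ matrices,
\[
N(dy)=Q(y)\nu(dy),\qquad Q(y)\geq O,\quad \Tr Q(y)=1,\quad \int\min\{1,|y|^2\}\,\nu(dy)<\infty .
\]
With $\delta(u,x,y):=u(x+y)+u(x-y)-2u(x)$, the associated nonlocal Hessian and Pucci operator are
\[
\Hs u(x):=\int\delta(u,x,y)\,N(dy),\qquad
\M^-u(x):=\inf_{\lambda Id\leq A\leq\Lambda Id}\Tr(A\,\Hs u(x)),
\]
where $0<\lambda\leq\Lambda$. The problem under study is
\begin{equation}\label{super}
\left\{
\begin{aligned}
\M^-u&\leq f&&\mbox{in }B_1,\\
u&\geq0&&\mbox{in }\R^n\setminus B_1,
\end{aligned}
\right.
\end{equation}
with $B_r$ the open ball of radius $r$ about the origin. Two families of examples should be kept in mind.
\begin{enumerate}
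\item[(a)] For $m=n$ and $Q(y)=y\otimes y/|y|^2$, the kernels are $|y|^{-2}y^TA(x)y\,\nu(dy)$.
\item[(b)] For diagonal $Q$, the operators are $\sum_{i=1}^ma_i(x)L_i$, where $L_1,\dots,L_m$ are arbitrary symmetric jump operators. This includes $-\sum_ia_i(x)(-\partial_i^2)^{\sigma_i/2}$ and sums of fractional Laplacians of different orders.
\end{enumerate}
The order of the equation enters through a single condition: for some $\sigma\in(0,2)$ and $c_0>0$,
\begin{equation}\label{H1}
\psi(\xi):=2\int(1-\cos(\xi\cdot y))\,\nu(dy)\geq c_0|\xi|^\sigma\quad\mbox{for }|\xi|\geq1.
\end{equation}
No density, scaling property or upper bound is required of $N$.

Our main result is the following Aleksandrov--Bakelman--Pucci (ABP) maximum principle.

\begin{thm}\label{main}
Assume \eqref{H1}, and let $p<\infty$ satisfy
\begin{equation}\label{range}
p\geq m\quad\mbox{and}\quad p>n/\sigma.
\end{equation}
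There is a constant $C=C(n,m,p,\sigma,c_0,\lambda,\Lambda)$ such that every viscosity supersolution $u\in L^\infty(\R^n)\cap LSC(\R^n)$ of \eqref{super} with $f\in C(\overline{B_1})$ satisfies
\begin{equation}\label{ABP}
-\inf_{B_1}u\leq C\|f^+\|_{L^p(B_1\cap\{u\leq0\})}.
\end{equation}
\end{thm}

In particular, the $L^n$ norm suffices in example (a) for every $\nu$ satisfying \eqref{H1} with $\sigma>1$.

If $N$ is spread out, uniform ellipticity can be dropped. For a symmetric matrix $X$, we put $\detp X:=\det X$ if $X\geq O$, and $\detp X:=0$ otherwise.

\begin{thm}\label{det}
Let $p<\infty$ satisfy \eqref{range}, and assume that
\begin{equation}\label{H2}
N(\R^n\setminus E)\geq c_0|E|^{-\sigma/n}Id\quad\mbox{for every open set $E$ with }0\in E\subset B_4 .
\end{equation}
If $u\in L^\infty(\R^n)\cap LSC(\R^n)$ is nonnegative outside $B_1$ and is a viscosity supersolution of $(\detp\Hs u)^{1/m}=f$ in $B_1$, where $0\leq f\in C(\overline{B_1})$, then \eqref{ABP} holds with $C=C(n,m,p,\sigma,c_0)$.

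Consequently, if $u\in C^2(\R^n)\cap L^\infty(\R^n)$ is nonnegative outside $B_1$ and $\Tr(A(x)\Hs u)\leq f$ in $B_1$, with measurable $f$ and $A>O$, then
\begin{equation}\label{Alek}
-\inf_{B_1}u\leq C\left\|\frac{f^+}{(\det A)^{1/m}}\right\|_{L^p(B_1)}.
\end{equation}
\end{thm}

Condition \eqref{H2} holds in example (a) whenever $\nu\geq|y|^{-n-\sigma}dy$. Indeed, for a unit vector $e$ and $R=C(n)|E|^{1/n}$, the set $\{y\in B_R\setminus E:|e\cdot y|\geq|y|/2\}$ has measure at least $|E|$.

The range \eqref{range} cannot be enlarged, even for radial kernels comparable to that of the fractional Laplacian.

\begin{thm}\label{sharp}
For all $n,m\geq1$ and $\sigma\in(0,2)$, there is a radial function $Q$, with values in the diagonal matrices, such that the following holds for $N=Q(y)|y|^{-n-\sigma}dy$ and $1\leq p<\infty$. An estimate of the form \eqref{ABP} is valid for all $0<\lambda\leq\Lambda$ if and only if $p$ satisfies \eqref{range}.
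\end{thm}

Thus, apart from the scaling condition $p>n/\sigma$, the ABP exponent is governed by the size of the coefficient matrix rather than by the dimension of the space. For second order equations the two coincide, and \eqref{Alek} with $p=m=n$ is Aleksandrov's estimate \cite[Section 9.1]{GT}.

We now describe earlier results for nonlocal equations. Caffarelli and Silvestre \cite{CS09} treated all symmetric kernels comparable to $|y|^{-n-\sigma}$, with a Riemann sum of $f$ in place of an integral. Mou and \'Swi\c{e}ch \cite{MS} obtained integral estimates in the presence of a nondegenerate second order term. For example (a) with $\nu=(2-\sigma)|y|^{-n-\sigma}dy$, Guillen and Schwab \cite{GS12} proved
\[
-\inf_{B_1}u\leq C\|f^+\|_{L^\infty}^{(2-\sigma)/2}\|f^+\|_{L^n}^{\sigma/2},
\]
and asked for which operators the solution must be small when $f$ is bounded and has small support. Kitano removed the $L^\infty$ norm for the same kernels, first for $\sigma$ near $2$ \cite{K1}, and then for $p>\max\{n/\sigma,p^*\}$, where $p^*<n$ depends on the ellipticity \cite{K2}. These three papers use a Riesz potential to pass to a second order equation, which requires that particular $\nu$. In the opposite direction, Jiang and Xu \cite{JX} recently showed that no $L^p$ estimate holds in the full class of \cite{CS09}, by changing the coefficient at infinitely many jump lengths. Theorems \ref{main} and \ref{sharp} determine what happens when there are $m$ independent coefficients.

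Let us outline the proofs. The classical argument bounds $\int\det D^2u$ from below by means of the gradient map. A nonlocal Hessian is not the derivative of a map, but the lower bound survives.

\begin{thm}\label{mass}
Let $N$ be any measure as above and let $\omega\geq O$ be a constant matrix. If $w\in C_c^2(\R^n)$, or if $w\in C_c(\R^n)$ and $\nu$ is finite, then
\begin{equation}\label{massineq}
\int_{\R^n}\bigl(\detp(\omega+\Hs w(x))-\det\omega\bigr)\,dx\geq0.
\end{equation}
\end{thm}

By the law of large numbers, \eqref{massineq} reduces to an inequality on the discrete cube $\{-1,1\}^J$. On the $m$-th power of an elliptic curve, $\detp$ measures the dimension of a space of meromorphic functions with prescribed poles, and the inequality on the cube becomes a dimension count. The count uses the leading coefficients of functions on a degenerating branched cover. This device comes from the theory of limit linear series \cite{EH}, and graph Laplacians arise in the same way in \cite{Ba}. It is also close in spirit to the non-Archimedean Monge--Amp\`ere equation \cite{BFJ} and to the polynomial method for joints \cite{YZ}. From \eqref{massineq} we obtain Theorems \ref{main} and \ref{det} by an iteration on level sets, as in the work of De Giorgi and Ko\l odziej \cite{Ko}. Theorem \ref{sharp} combines staircase laminates \cite{CFM} with the separation of jump lengths used in \cite{JX}.

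\begin{rem}
Condition \eqref{H1} remains true when $\sigma$ is decreased. Hence the constant in Theorem \ref{main} stays bounded as the order of the equation tends to $2$. For the special kernel of \cite{GS12,K1,K2}, those papers also allow singular matrices with $\Tr A\geq\lambda$, a case which Theorem \ref{main} does not include. We make no claim about classes of kernels that cannot be written with a finite $m$.
\end{rem}

\section{Preliminaries}

We write $|E|$ for the Lebesgue measure of a set, $\chi_E$ for its indicator function, and $a^\pm:=\max\{\pm a,0\}$. Since $\detp X$ is the product of the positive parts of the eigenvalues of $X$, the function $\detp$ is nondecreasing and locally Lipschitz. We set $\Pu(X):=\inf_{\lambda Id\leq A\leq\Lambda Id}\Tr(AX)$, so that $\M^-u=\Pu(\Hs u)$.

For $k\geq1$, let $N_k$ be the restriction of $N$ to $\{|y|\geq1/k\}$, and let $\Hs_k$ be the corresponding operator. The measure $N_k$ is finite. We shall often use that $\Hs_kw(x)\leq\Hs_kv(x)$ whenever $w\leq v$ in $\R^n$ and $w(x)=v(x)$.

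\begin{dfn}
Let $\Phi$ be a continuous nondecreasing function of a symmetric matrix. A function $u\in L^\infty(\R^n)\cap LSC(\R^n)$ is a viscosity supersolution of $\Phi(\Hs u)=f$ in $B_1$ if the following holds. Suppose that $x\in B_1$, $V$ is a neighborhood of $x$, and $\phi\in C^2(\overline V)$ satisfies $\phi\leq u$ in $V$ and $\phi(x)=u(x)$. Then the function $\tilde u$ equal to $\phi$ in $V$ and to $u$ elsewhere satisfies $\Phi(\Hs\tilde u(x))\leq f(x)$.
\end{dfn}

The first lemma is the usual regularization by inf-convolution.

\begin{lem}\label{reg}
Let $u$ be such a supersolution, with $\Phi\geq0$, $0\leq f\in C(\overline{B_1})$ and $u\geq0$ outside $B_1$. Let $1\leq p<\infty$ and $F>\|f\|_{L^p(B_1\cap\{u\leq0\})}$. Then there is a bounded Lipschitz function $v\leq u$ such that $\{v<0\}\subset B_2$ and
\begin{equation}\label{regF}
\|\Phi(\Hs_kv)\|_{L^p(\{v<0\})}\leq F\quad\mbox{for all large }k.
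\end{equation}
\end{lem}

\begin{proof}
For small $h>0$, let $v(x):=\inf_z\{u(z)+|x-z|^2/(2h)\}$. The infimum is attained at a point with $|z-x|\leq r_h:=2(h\|u\|_\infty)^{1/2}$. The function $v$ is bounded, Lipschitz and semiconcave. Hence it is twice differentiable almost everywhere, and $\Hs_kv\leq C_hId$ for all $k$.

If $v(x)<0$, then $u(z)<0$. So $z\in B_1$, and $x\in B_2$. Suppose in addition that $v$ is twice differentiable at $x$. We have
\[
u(z+y)-u(z)\geq v(x+y)-v(x)\quad\mbox{for all }y.
\]
Therefore $\phi(z+y):=u(z)+Dv(x)\cdot y-C_x|y|^2$ is a test function in $\{|y|<1/k\}$ for some $C_x>0$ and all large $k$, and
\[
\Phi\Bigl(\Hs_kv(x)-2C_x\int_{|y|<1/k}|y|^2\,\nu(dy)\,Id\Bigr)\leq f(z).
\]
As $k\to\infty$, we have $\Hs_kv(x)\to\Hs v(x)$, and so $\Phi(\Hs v(x))\leq f_h(x)$. Here $f_h(x)$ is the maximum of $f$ over the points of the compact set $K:=\overline{B_1}\cap\{u\leq0\}$ within distance $r_h$ of $x$, and $f_h(x):=0$ if there are none. Since $f_h\downarrow f\chi_K$ as $h\downarrow0$, we may fix $h$ with $\|f_h\|_{L^p}<F$. Dominated convergence gives \eqref{regF}.
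\end{proof}

\begin{lem}\label{iter}
Let $a:[0,\infty)\to[0,\infty)$ be nonincreasing, and let $\alpha,\gamma,B>0$. If $t^\alpha a(s+t)\leq B^\alpha a(s)^{1+\alpha\gamma}$ for all $s\geq0$ and $t>0$, then $a(s)=0$ for $s\geq C(\alpha,\gamma)Ba(0)^\gamma$.
\end{lem}

\begin{proof}
Assume $a(0)>0$, and put $s_0:=0$, $s_{j+1}:=s_j+2^{1/\alpha}B(2^{-j}a(0))^\gamma$. By induction, $a(s_j)\leq2^{-j}a(0)$. The sequence $s_j$ converges to $C(\alpha,\gamma)Ba(0)^\gamma$.
\end{proof}

Finally, we recall the facts from algebraic geometry that we need. Let $T:=\C/(\Z+\sqrt{-1}\,\Z)$ and $Z:=T^m$, and let $\K$ be the field of meromorphic functions on $Z$. Each irreducible hypersurface $P\subset Z$ defines an order of vanishing $\ord_P$ on $\K$. A divisor $D$ is a finite sum of such hypersurfaces with integer coefficients $\mult_PD$. We put
\[
H^0(D):=\{a\in\K:\ord_Pa+\mult_PD\geq0\mbox{ for all }P\},\qquad h^0(D):=\dim_\C H^0(D).
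\]
For $b\in\Z^m\setminus\{0\}$ and $q\in T$, let $[b,q]$ be the divisor obtained by pulling back the point $q$ under the map $z\mapsto b\cdot z$. For a divisor $D=\sum_id_i[b_i,q_i]$, we call $X=\sum_id_i\,b_i\otimes b_i$ the \emph{matrix of $D$}. It is the matrix of the Hermitian form that represents the first Chern class of $D$. The next lemma is the classical count of theta functions; see \cite[Chapter 3]{BL}.

\begin{lem}\label{RR}
Let $D$ have matrix $X$. If $X>O$, then $h^0(D)=\det X$. If $X$ has a negative eigenvalue, then $h^0(D)=0$.
\end{lem}

Adding the effective divisor $\sum_i[e_i,0]$ does not decrease $h^0$. Hence in all cases
\begin{equation}\label{upper}
h^0(D)\leq\detp(X+Id).
\end{equation}

\section{Proof of Theorem \ref{mass}}

Let $\Sigma:=\{-1,1\}^J$. For $\e\in\Sigma$, we denote by $\e^j$ the point obtained by changing the sign of $\e_j$. For a function $U$ on $\Sigma$, we set $\nabla_jU(\e):=U(\e^j)-U(\e)$.

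\begin{lem}\label{count}
Let $\phi_1,\dots,\phi_J\in\K\setminus\{0\}$, and let $D_j$ be the divisor of zeros of $\phi_j$. Assume that no two of the $D_j$ have a common component. Then for every divisor $L$ and every $U:\Sigma\to\Z$,
\begin{equation}\label{counteq}
2^Jh^0(L)\leq\sum_{\e\in\Sigma}h^0\Bigl(L+\sum_{j=1}^J(1+\nabla_jU(\e))D_j\Bigr).
\end{equation}
\end{lem}

\begin{proof}
We work with formal Laurent series in a variable $t$, and write $\ord_t$ for the lowest power that occurs. Let $W:=H^0(L)$, and define by the binomial series
\[
r_j:=(1-t\phi_j^{-2})^{1/2}=1-\tfrac12t\phi_j^{-2}-\cdots\in\K[[t]].
\]
Its coefficients are polynomials in $\phi_j^{-1}$. Given a family $a=(a_S)$ of series $a_S\in W((t))$, indexed by the subsets $S\subset\{1,\dots,J\}$, we put
\[
s_\e:=\sum_Sa_S\prod_{j\in S}\e_jr_j\in\K((t))\qquad(\e\in\Sigma).
\]
Let $M$ be the $\C[[t]]$-module of all $a$ such that $\ord_ts_\e\geq-U(\e)$ for every $\e$. For $a\in M$, let $\bar s_\e\in\K$ be the coefficient of $t^{-U(\e)}$ in $s_\e$.

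\smallskip\noindent\emph{Step 1. The families $(\bar s_\e)_{\e\in\Sigma}$ form a complex vector space of dimension $2^Jh^0(L)$.}
We have
\[
a_S\prod_{j\in S}r_j=2^{-J}\sum_\e s_\e\prod_{j\in S}\e_j,
\]
and $\ord_tr_j=0$. Hence $t^cM_0\subset M\subset t^{-c}M_0$, where $M_0:=W[[t]]^{2^J}$ and $c:=\max|U|$. Since $\C[[t]]$ is a principal ideal domain, $M$ is free of rank $2^Jh^0(L)$. All the $\bar s_\e$ vanish exactly when $t^{-1}a\in M$. Thus the image of the linear map $a\mapsto(\bar s_\e)$ is isomorphic to $M/tM$, which has the stated dimension.

\smallskip\noindent\emph{Step 2. Each $\bar s_\e$ belongs to $H^0(L+\sum_j(1+\nabla_jU(\e))D_j)$.}
Fix an irreducible hypersurface $P$, and let $\Oo:=\{g\in\K:\ord_Pg\geq0\}$. Choose $\ell\in\K$ with $\ord_P\ell=\mult_PL$, so that $\ell W\subset\Oo$. Note that $r_i\in\Oo[[t]]$ unless $P$ is a component of $D_i$. If $P$ is a component of no $D_i$, then $\ell s_\e\in\Oo((t))$. Hence $\ell\bar s_\e\in\Oo$, which is the required condition along $P$.

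Otherwise $P$ is a component of exactly one $D_j$. Write $\phi:=\phi_j\in\Oo$, $\rho:=\phi r_j$ and $d:=\nabla_jU(\e)$. Separating the sets $S$ that contain $j$ from the others, we find $A,B\in\Oo((t))$ with
\[
\phi\ell s_\e=A+\rho B,\qquad\phi\ell s_{\e^j}=A-\rho B.
\]
Put $\zeta_\pm:=\phi\pm\rho$. Since $\rho^2=\phi^2-t$, we have $\zeta_+\zeta_-=t$. The constant term of $\zeta_+$ is $2\phi$, so $\ord_t\zeta_+=0$ and $\ord_t\zeta_-=1$. Using $\rho^2\in\Oo[t]$, and $\zeta_\pm^{-1}=t^{-1}\zeta_\mp$ when $d<0$, we obtain $A',B'\in\Oo((t))$ such that
\[
t^{U(\e)}\zeta_+^d\,\phi\ell s_\e=A'+\rho B',\qquad
t^{U(\e)}\zeta_-^d\,\phi\ell s_{\e^j}=A'-\rho B'.
\]
Both left hand sides have $\ord_t\geq0$. For the second one this holds because $U(\e)+d=U(\e^j)$. Taking the sum and the difference, and using $\ord_t\rho=0$, we see that $A',B'\in\Oo[[t]]$. The constant term of the first identity is therefore
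\[
(2\phi)^d\phi\ell\bar s_\e=A'(0)+\phi B'(0)\in\Oo.
\]
This says that $\ord_P\bar s_\e+\mult_PL+(1+d)\mult_PD_j\geq0$, as required.

Steps 1 and 2 together give \eqref{counteq}.
\end{proof}

\begin{lem}\label{cube}
Let $\omega,X_1,\dots,X_J$ be nonnegative definite $m\times m$ matrices. For every $U:\Sigma\to\R$,
\begin{equation}\label{cubeeq}
2^{-J}\sum_{\e\in\Sigma}\detp\Bigl(\omega+\sum_{j=1}^J\nabla_jU(\e)X_j\Bigr)\geq\det\omega.
\end{equation}
\end{lem}

\begin{proof}
Both sides are continuous in the data and homogeneous of degree $m$ in $(\omega,X_1,\dots,X_J)$. We may therefore approximate by rational data and clear denominators. So we assume that $U$ is integer valued, that $\omega>O$ is a sum of matrices $b\otimes b$, and that $X_j=2\sum_lb_{jl}\otimes b_{jl}$, where all the vectors lie in $\Z^m\setminus\{0\}$.

Let $L$ be a divisor with matrix $\omega$. With $\wp$ the Weierstrass function of $T$, set
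\[
\phi_j(z):=\prod_l\bigl(\wp(b_{jl}\cdot z)-c_{jl}\bigr).
\]
For fixed $b$, the sets $\{\wp(b\cdot z)=c\}$, $c\in\C$, are pairwise disjoint. Hence the constants $c_{jl}$ can be chosen successively so that the zero set of each factor shares no component with the zeros of another factor or with the poles of any factor. Since $\wp$ has degree two, the divisor of zeros $D_j$ of $\phi_j$ then has matrix $X_j$.

We apply Lemma \ref{count} to $kL$ and $kU$, where $k$ is a positive integer. By Lemma \ref{RR} and \eqref{upper},
\[
2^Jk^m\det\omega\leq\sum_\e\detp\Bigl(k\omega+k\sum_j\nabla_jU(\e)X_j+\sum_jX_j+Id\Bigr).
\]
Dividing by $k^m$ and letting $k\to\infty$, we get \eqref{cubeeq}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{mass}.}
Suppose first that $N$ has finite support, say $\Hs w(z)=\sum_{i=1}^I\delta(w,z,y_i)X_i$ with $X_i\geq O$. For $\beta\in[0,1]^I$, define
\begin{align*}
\Hs^\beta w(z)&:=2\sum_{i=1}^I\bigl(\beta_iw(z+y_i)+(1-\beta_i)w(z-y_i)-w(z)\bigr)X_i,\\
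G(\beta)&:=\int_{\R^n}\bigl(\detp(\omega+\Hs^\beta w(z))-\det\omega\bigr)\,dz.
\end{align*}
The function $G$ is continuous, and we must show that $G(\frac12,\dots,\frac12)\geq0$.

Given a positive integer $q$, consider the cube with coordinates $\e_{il}$, where $1\leq i\leq I$ and $1\leq l\leq q$. Put $Y(\e):=-\frac12\sum_{i,l}\e_{il}y_i$, and let $\beta_i(\e)$ be the proportion of indices $l$ with $\e_{il}=1$. Changing the sign of $\e_{il}$ adds $\e_{il}y_i$ to $Y(\e)$. Hence, for fixed $x$, the function $U(\e):=w(x+Y(\e))$ satisfies
\[
\sum_{i,l}\nabla_{il}U(\e)\,\frac{2X_i}{q}=\Hs^{\beta(\e)}w(x+Y(\e)).
\]
We apply Lemma \ref{cube}, subtract $\det\omega$, and integrate in $x$. By translation invariance of the Lebesgue measure,
\[
2^{-Iq}\sum_\e G(\beta(\e))\geq0.
\]
By the law of large numbers, the left hand side tends to $G(\frac12,\dots,\frac12)$ as $q\to\infty$.

Since $\detp$ is locally Lipschitz, the integral in \eqref{massineq} is continuous under $L^1$ convergence of $\Hs w$ with a uniform $L^\infty$ bound. If $\nu$ is finite, we approximate $N$ by finitely supported measures: we discard its mass outside a large ball, cut the ball into small cells, and move the mass of each cell to one of its points. This gives the required convergence, because translations are continuous in $L^1$. Finally, if $w\in C_c^2(\R^n)$, then $\delta(w,\cdot,y)$ is bounded by $C\min\{1,|y|^2\}$ in both $L^1$ and $L^\infty$. So $\Hs_kw\to\Hs w$ in both norms, and \eqref{massineq} follows. $\quad\Box$

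\section{Proofs of Theorems \ref{main} and \ref{det}}

For Theorem \ref{main}, we apply Lemma \ref{reg} with $\Phi=\Pu^+$ and $f^+$. For Theorem \ref{det}, we apply it with $\Phi=(\detp)^{1/m}$. In both cases, fix $F>\|f^+\|_{L^p(B_1\cap\{u\leq0\})}$, let $v$ be the resulting function, and set
\[
\Omega_s:=\{v<-s\}\subset B_2\quad(s\geq0),\qquad\gamma:=\frac\sigma n-\frac1p>0.
\]
Since $p\geq m$, H\"older's inequality and \eqref{regF} give
\begin{equation}\label{holder}
\int_{\Omega_s}\Phi(\Hs_kv)^m\,dx\leq F^m|\Omega_s|^{1-m/p}\quad\mbox{for all large }k.
\end{equation}
As $v\leq u$ and the sets $\Omega_s$ are open, it is enough to prove that $|\Omega_s|=0$ for $s\geq CF$. We begin with Theorem \ref{det}, whose proof is shorter.

\medskip
\noindent{\bf Proof of Theorem \ref{det}.}
Let $s\geq0$ and $t>0$, with $\Omega_s\neq\emptyset$. Put
\[
w:=\min\{v+s+t,0\}=v+s+t-(v+s+t)^+,\qquad\omega:=c_0t|\Omega_s|^{-\sigma/n}Id.
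\]
Let $x\in\Omega_{s+t}$. The function $(v+s+t)^+$ vanishes at $x$ and is at least $t$ outside $\Omega_s$. Moreover, $E:=\Omega_s-x$ is contained in $B_4$ and contains $B_{1/k}$ as soon as $k\geq\Lip(v)/t$. For such $k$, \eqref{H2} yields
\[
\Hs_kw(x)\leq\Hs_kv(x)-tN(\R^n\setminus E)\leq\Hs_kv(x)-\omega.
\]
Outside $\Omega_{s+t}$, the function $w$ takes its maximum value $0$, so $\detp(\omega+\Hs_kw)\leq\det\omega$ there. Theorem \ref{mass} for $N_k$ and \eqref{holder} now give
\[
|\Omega_{s+t}|\det\omega\leq\int_{\Omega_{s+t}}\detp(\Hs_kv)\,dx\leq F^m|\Omega_s|^{1-m/p}.
\]
That is, $t^m|\Omega_{s+t}|\leq(F/c_0)^m|\Omega_s|^{1+m\gamma}$. Lemma \ref{iter} proves the first assertion.

For the second, note that $u$ is a viscosity supersolution with the continuous right hand side $(\detp\Hs u)^{1/m}$. By the arithmetic-geometric mean inequality, this function is at most $f^+/(m(\det A)^{1/m})$. $\quad\Box$
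\medskip

Under the weaker assumption \eqref{H1}, we replace the truncation of $v$ by an envelope. For the rest of this section, $\Phi=\Pu^+$ and constants depend only on $n,m,p,\sigma,c_0,\lambda,\Lambda$. Fix $s\geq0$ with $\Omega:=\Omega_s\neq\emptyset$, and put
\[
g:=\min\{v+s,0\},\qquad\tau:=F|\Omega|^{-1/p}.
\]

\begin{lem}\label{env}
For all large $k$, there is a compactly supported function $w\leq g$ with $\Lip(w)\leq\Lip(g)$ such that
\begin{equation}\label{enveq}
|\{w<0\}|\leq C_1|\Omega|,\qquad\|\Tr\Hs_kw\|_{L^1(\R^n)}\leq C_1\tau|\Omega|.
\end{equation}
\end{lem}

\begin{proof}
Let $w$ be the pointwise supremum of all bounded continuous functions $\varphi$ such that
\begin{equation}\label{adm}
\varphi\leq g\quad\mbox{and}\quad\tau Id+\Hs_k\varphi\geq O\quad\mbox{in }\R^n.
\end{equation}
If $\eta\in C_c^\infty(\R^n)$ is nonnegative and equals $1$ on $B_1$, then $-\|g\|_\infty\eta(\cdot/R)$ satisfies \eqref{adm} for large $R$. Hence $w$ is bounded and has compact support. If $\varphi$ satisfies \eqref{adm}, so does $\varphi(\cdot+z)-\Lip(g)|z|$. Hence $\Lip(w)\leq\Lip(g)$. For every such $\varphi$,
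\[
\Hs_kw(x)\geq\Hs_k\varphi(x)-2(w(x)-\varphi(x))N_k(\R^n).
\]
It follows that the continuous matrix function $X:=\tau Id+\Hs_kw$ is nonnegative definite. We estimate $\det X(x)$ in three cases.

(i) If $w(x)<g(x)$, then $\det X(x)=0$. Otherwise $X$ would be uniformly positive definite near $x$. Adding to $w$ a small nonnegative bump supported near $x$ would then preserve \eqref{adm}, since it can only increase $\Hs_kw$ away from its support. This contradicts the definition of $w$.

(ii) If $w(x)=g(x)<0$, then $x\in\Omega$ and $w\leq v+s$, with equality at $x$. Therefore
\[
\lambda\Tr X(x)=\Pu(X(x))\leq m\Lambda\tau+\Phi(\Hs_kv(x)),
\]
and $\det X(x)\leq C(\tau^m+\Phi(\Hs_kv(x))^m)$.

(iii) If $w(x)=0$, then $\Hs_kw(x)\leq O$, so that $O\leq X(x)\leq\tau Id$. The least eigenvalue of $X(x)$ is at most $\Tr X(x)/m$, whence
\[
\det X(x)\leq\tau^m-\frac{\tau^{m-1}}{m}|\Tr\Hs_kw(x)|.
\]

Let $S:=\{w<0\}$. We insert (i)--(iii) into Theorem \ref{mass} with $\omega=\tau Id$, and use \eqref{holder}. This gives
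\[
\tau^m|S|+\frac{\tau^{m-1}}{m}\int_{\R^n\setminus S}|\Tr\Hs_kw|\,dx
\leq\int_S\det X\,dx\leq C\tau^m|\Omega|.
\]
The first estimate in \eqref{enveq} follows. For the second, note that $\Tr\Hs_kw$ has integral zero and is bounded below by $-m\tau$. Thus
\[
\|\Tr\Hs_kw\|_{L^1}=2\int(\Tr\Hs_kw)^-dx\leq2m\tau|S|+2\int_{\R^n\setminus S}|\Tr\Hs_kw|\,dx\leq C\tau|\Omega|.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $P_t$ and $P^k_t$ be the convolution semigroups generated by $\Tr\Hs$ and $\Tr\Hs_k$. The Fourier multiplier of $P_t$ is $e^{-t\psi}$. For $0<|\xi|\leq1$, choose an integer $j$ with $1\leq j|\xi|\leq2$. Since $1-\cos j\theta\leq j^2(1-\cos\theta)$, condition \eqref{H1} gives $\psi(\xi)\geq j^{-2}\psi(j\xi)\geq c_0|\xi|^2/4$. Consequently,
\[
\|P_t\|_{L^1\to L^\infty}\leq(2\pi)^{-n}\int e^{-t\psi}d\xi\leq C(t^{-n/\sigma}+t^{-n/2}).
\]
Because $|\Omega|\leq|B_2|$, we can fix $t=C_2|\Omega|^{\sigma/n}$ with $C_2$ so large that
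\begin{equation}\label{time}
C_1|\Omega|\,\|P_t\|_{L^1\to L^\infty}\leq\tfrac12.
\end{equation}

Let $w$ be given by Lemma \ref{env}, and let $S=\{w<0\}$. Since $P_t^k$ is a contraction semigroup on $L^1$, we have
\[
\|w-P_t^kw\|_{L^1}\leq t\|\Tr\Hs_kw\|_{L^1}\leq C_1t\tau|\Omega|.
\]
The operator $P_t$ is the composition of $P_t^k$ with convolution by a probability measure whose second moment is $2t\int_{|y|<1/k}|y|^2\nu(dy)$. Hence
\[
\|P_t^kw-P_tw\|_\infty\leq\Lip(g)\Bigl(2t\int_{|y|<1/k}|y|^2\,\nu(dy)\Bigr)^{1/2}=:\eta_k,
\]
and $\eta_k\to0$. Integrating over $S$ and using \eqref{enveq} and \eqref{time}, we get
\[
\|w\|_{L^1}\leq\int_S|P_tw|\,dx+\eta_k|S|+\|w-P_t^kw\|_{L^1}
\leq\tfrac12\|w\|_{L^1}+C_1|\Omega|(\eta_k+t\tau).
\]
Now $w\leq g\leq0$, and $g$ does not depend on $k$. Letting $k\to\infty$, we conclude that
\[
\|g\|_{L^1}\leq2C_1t\tau|\Omega|=CF|\Omega_s|^{1+\gamma}.
\]
In particular, $t'|\Omega_{s+t'}|\leq CF|\Omega_s|^{1+\gamma}$ for all $t'>0$. Lemma \ref{iter} completes the proof. $\quad\Box$

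\section{Proof of Theorem \ref{sharp}}

Let $r_k:=e^{-k^2}$ and $R_k:=(r_kr_{k+1})^{-1/2}$ for $k\geq1$. For $1\leq i\leq m$, let $F_i$ be the union of the annuli $\{r_{k+1}\leq|y|<r_k\}$ with $k\equiv i\pmod m$. We add $\{|y|\geq r_1\}$ to $F_1$, and define $Q:=e_i\otimes e_i$ on $F_i$. Then $\Hs u$ is diagonal, with entries
\[
L_iu(x):=\int_{F_i}\delta(u,x,y)\frac{dy}{|y|^{n+\sigma}}.
\]
Let $-\psi_i$ be the symbol of $L_i$. We have $\psi_i\geq0$ and $\sum_i\psi_i(\xi)=c|\xi|^\sigma$, where $c=c(n,\sigma)>0$. In particular, \eqref{H1} holds.

The next lemma shows that each $L_iu$ can be made to oscillate while the others are almost unchanged.

\begin{lem}\label{osc}
Let $1\leq i\leq m$, $1\leq p<\infty$ and $\eta>0$. Let $E\subset B_1$ be measurable, and let $\Gamma$ be a bounded measurable $2\pi$-periodic function with mean zero. For every large $k\equiv i\pmod m$, there is $\varphi\in C_c^\infty(B_1)$ such that $\|\varphi\|_\infty\leq\eta$ and
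\[
\|L_j\varphi-\delta_{ij}\chi_E\,\Gamma(R_kx_1)\|_{L^p(B_1)}\leq\eta\qquad(1\leq j\leq m).
\]
\end{lem}

\begin{proof}
By density in $L^p$, we may replace $\Gamma$ by a trigonometric polynomial with mean zero, and then $\chi_E$ by a function $G\in C_c^\infty(B_1)$. By linearity, and taking real parts at the end, it suffices to treat $\Gamma(\theta)=e^{\sqrt{-1}\,\ell\theta}$ with $\ell\in\Z\setminus\{0\}$.

Let $k\to\infty$ with $k\equiv i$. Since $R_kr_k\to\infty$ and $R_kr_{k+1}\to0$, we have $\chi_{R_kF_j}\to\delta_{ij}$ pointwise on $\R^n\setminus\{0\}$. A change of variables and dominated convergence give
\[
\mu_k(\xi):=\frac{\psi_j(\xi+\ell R_ke_1)}{c|\ell R_k|^\sigma}\to\delta_{ij},\qquad0\leq\mu_k(\xi)\leq(1+|\xi|)^\sigma.
\]
Take $\varphi:=-(c|\ell R_k|^\sigma)^{-1}G(x)\Gamma(R_kx_1)$, which tends to $0$ uniformly. Then $L_j\varphi$ equals $\Gamma(R_kx_1)$ times the inverse Fourier transform of $\mu_k\widehat G$. The latter tends to $\delta_{ij}G$ uniformly, because $\widehat G$ decays rapidly.
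\end{proof}

\noindent{\bf Proof of Theorem \ref{sharp}.}
If \eqref{range} holds, we apply Theorem \ref{main}. If $p\leq n/\sigma$, then \eqref{ABP} fails for all $\lambda$ and $\Lambda$. Indeed, $\M^-u\leq-\lambda c(-\Delta)^{\sigma/2}u$, and the Green function of $(-\Delta)^{\sigma/2}$ in $B_1$ with pole at $0$ does not belong to $L^{p/(p-1)}$.

It remains to treat $1\leq p<m$. Choose $\frac12<\theta<\theta'<1$ with $2^p(\theta')^m<1$, and define $\kappa>0$ by $1+\kappa=\theta/(1-\theta)$. Let $\Gamma$ equal $1$ on a fraction $\theta$ of the period and $-1-\kappa$ on the rest, so that its mean is zero. Take $\lambda:=1$ and $\Lambda:=1+2m/\kappa$. For a diagonal matrix with entries $H=(H_1,\dots,H_m)$, we have
\[
\Pu(H)=\sum_i(H_i^+-\Lambda H_i^-).
\]

We construct a function $H:B_1\to\R^m$ and a set $E\subset B_1$ in $l$ rounds of $m$ steps each, starting from $H=(1,\dots,1)$ and $E=B_1$. Before the $i$-th step of the round numbered $j=0,\dots,l-1$, the following holds with $t=2^j$:
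\begin{itemize}
\item on $E$, the first $i-1$ entries of $H$ equal $2t$ and the others equal $t$;
\item on $B_1\setminus E$, we have $\Pu(H)\leq0$.
\end{itemize}
The step consists of adding $t\chi_E\Gamma(R_kx_1)$ to $H_i$, and replacing $E$ by $E\cap\{\Gamma(R_kx_1)=1\}$. Here $k\equiv i\pmod m$ is taken so large that $|E|$ is multiplied by at most $\theta'$, and that Lemma \ref{osc} applies to $t\Gamma$ with $\eta=1/(ml^2)$. On the new set $E$, we have $H_i=2t$. On the part that was removed, $H_i=-\kappa t$, so that $\Pu(H)\leq2mt-\Lambda\kappa t\leq0$. The two properties are therefore preserved.

After $l$ rounds, $H=(2^l,\dots,2^l)$ on $E$ and $|E|\leq(\theta')^{ml}|B_1|$. Hence
\[
\|\Pu(H)^+\|_{L^p(B_1)}^p\leq m^p|B_1|\bigl(2^p(\theta')^m\bigr)^l\to0\quad\mbox{as }l\to\infty.
\]
Fix $\rho\in C_c^\infty(B_1)$ with $\rho(0)<0$ and $L_i\rho\leq1$ for all $i$. Let $u_l\in C_c^\infty(B_1)$ be the sum of $\rho$ and the $ml$ functions $\varphi$ supplied by Lemma \ref{osc}. Then $\|u_l-\rho\|_\infty\leq1/l$, and $\|(L_iu_l-H_i)^+\|_{L^p(B_1)}\leq1/l$ for each $i$. Since $\Pu$ is nondecreasing and Lipschitz, the continuous functions $f_l:=(\M^-u_l)^+$ tend to $0$ in $L^p(B_1)$. On the other hand, $u_l$ satisfies \eqref{super} with $f=f_l$, and $u_l(0)\to\rho(0)<0$. Thus \eqref{ABP} fails. $\quad\Box$

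\begin{thebibliography}{99}

\bibitem{Ba} M. Baker, Specialization of linear systems from curves to graphs, Algebra Number Theory {\bf 2} (2008), 613--653.

\bibitem{BL} C. Birkenhake and H. Lange, Complex Abelian Varieties, 2nd ed., Springer, 2004.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, Solution to a non-Archimedean Monge--Amp\`ere equation, J. Amer. Math. Soc. {\bf 28} (2015), 617--667.

\bibitem{CS09} L. Caffarelli and L. Silvestre, Regularity theory for fully nonlinear integro-differential equations, Comm. Pure Appl. Math. {\bf 62} (2009), 597--638.

\bibitem{CFM} S. Conti, D. Faraco and F. Maggi, A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions, Arch. Ration. Mech. Anal. {\bf 175} (2005), 287--300.

\bibitem{EH} D. Eisenbud and J. Harris, Limit linear series: basic theory, Invent. Math. {\bf 85} (1986), 337--371.

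\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{GS12} N. Guillen and R. W. Schwab, Aleksandrov--Bakelman--Pucci type estimates for integro-differential equations, Arch. Ration. Mech. Anal. {\bf 206} (2012), 111--157.

\bibitem{JX} Y. Jiang and L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162.

\bibitem{K1} S. Kitano, ABP maximum principles for fully nonlinear integro-differential equations with unbounded inhomogeneous terms, arXiv:2207.06724.

\bibitem{K2} S. Kitano, $W^{\sigma,p}$ a priori estimates for fully nonlinear integro-differential equations, arXiv:2207.06728.

\bibitem{Ko} S. Ko\l odziej, The complex Monge--Amp\`ere equation, Acta Math. {\bf 180} (1998), 69--117.

\bibitem{MS} C. Mou and A. \'Swi\c{e}ch, Aleksandrov--Bakelman--Pucci maximum principles for a class of uniformly elliptic and parabolic integro-PDE, J. Differential Equations {\bf 264} (2018), 2708--2736.

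\bibitem{YZ} H.-H. H. Yu and Y. Zhao, Joints tightened, Amer. J. Math. {\bf 145} (2023), 569--583.

\end{thebibliography}

\end{document}
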